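\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\KK{\mathbb{K}}
\def\bigO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title[Liouvillian first integrals in polynomial time]{Computation of Liouvillian first integrals in polynomial time without degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D=A\partial_X+B\partial_Y$ be a planar polynomial derivation of degree $d$ which has a Liouvillian first integral but no rational one. The degrees of its Darboux polynomials and of its integrating factors cannot be bounded in terms of $d$. We prove that the Riccati equation is the only reason for this: unless $D$ is the pull-back of a Riccati equation, these degrees are at most $d^{\bigO(1)}$. In all cases, $D$ has a first integral which is the quotient of two solutions of $\partial_Y^2u=Fu$, with $F$ rational of degree at most $d^{\bigO(1)}$. No hypothesis is made on the singularities. When $A$ and $B$ have integer coefficients of height at most $\mathcal{H}$, we deduce a deterministic algorithm which takes no degree bound as input and computes such a first integral with $(d\log\mathcal{H})^{\bigO(1)}$ binary operations.
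\end{abstract}

\maketitle

\section*{Introduction}

We consider a planar polynomial vector field, written as a derivation
$$D=A(X,Y)\partial_X+B(X,Y)\partial_Y,$$
where $A,B\in\CC[X,Y]$ are coprime and have degree at most $d$, with $d\geq 2$. A \emph{first integral} is a non-constant function $\Phi$ with $D(\Phi)=0$. A \emph{Darboux polynomial} is a polynomial $f$ which divides $D(f)$. An \emph{integrating factor} is a function $R\neq0$ with $D(R)=-\dv(A,B)R$.

Darboux polynomials and first integrals of degree at most $N$ can be computed in a time which is polynomial in $N$, see \cite{Che11,CC20}. The user has to supply $N$, and no function of $d$ is a safe choice. Take for instance the quadratic derivation of \cite{CG03},
\begin{equation}\label{hermite}
D=\partial_X+(2n+2XY+Y^2)\partial_Y. \tag{$*$}
\end{equation}
If $H_n$ is the Hermite polynomial, then $f=H_n(X)Y+H_n'(X)$ is an irreducible Darboux polynomial and $e^{X^2}/f^2$ is an integrating factor. So $D$ has a Liouvillian first integral. However $\deg f=n+1$ is exponential in the bit-size of $D$, and this integrating factor cannot even be written down in polynomial time.

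The derivation \eqref{hermite} is a Riccati equation, so its first integral has another description, which is very short: it is the quotient of two solutions of $\partial_Y^2u=0$. In this paper we show that a short description of this kind exists for every derivation which has a Liouvillian first integral and no rational one.

\subsection*{Related results}
The use of invariant algebraic curves to integrate $D$ goes back to Darboux \cite{Dar78}, and the problem of bounding their degree to Poincar\'e \cite{Poi91}. Prelle and Singer \cite{PS83} proved that an elementary first integral gives an algebraic integrating factor. Singer \cite{Sin92} proved that a Liouvillian first integral gives an integrating factor $R$ such that $dR/R$ is rational. Both results become algorithms once a degree bound is given.

Ch\`eze \cite{Che11} showed that the extactic curve of \cite{Per01} computes Darboux polynomials and rational first integrals of bounded degree in polynomial time. He asked whether Liouvillian first integrals can also be computed efficiently. Ch\`eze and Combot \cite{CC20} answered this question when a degree bound is part of the input. They also introduced the representation by a second order equation that we use.

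Carnicer \cite{Car94} proved that invariant curves have degree at most $d+2$ if there is no dicritical singularity. In general no bound in terms of $d$ exists, even without rational first integral: see \cite{MO01,CL02,CG03}.

The closest result to ours is due to Cousin, Lins Neto and Pereira \cite{CLP22}. They assume, as we do, that there is a Liouvillian first integral and no rational one. They prove that some invariant curve has degree at most $12(d-1)$. They also bound the degree of an integrating factor in terms of $d$, of the reduction of the singularities and of the Camacho--Sad indices. Example \eqref{hermite} shows that such local data cannot be removed from their bound.

\subsection*{Main results}
We need three definitions.
\begin{itemize}
\item If $dR/R$ is rational, the \emph{degree} of the integrating factor $R$ is the larger of the degrees of $\partial_XR/R$ and $\partial_YR/R$.
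\item A \emph{Riccati first integral of degree $N$} is a first integral which is the quotient of two solutions of $\partial_Y^2u=Fu$, where $F\in\CC(X,Y)$ has degree $N$. It is represented by $F$.
\item We say that $D$ is the \emph{pull-back of a Riccati equation} if there are algebraically independent $x,w\in\CC(X,Y)$ such that $D(w)/D(x)$ is a polynomial of degree at most $2$ in $w$ with coefficients in $\CC(x)$.
\end{itemize}

\begin{Thm}\label{Thm1}
There is an absolute constant $c$ with the following property. Suppose that $D$ has a Liouvillian first integral and no rational first integral.
\begin{enumerate}
\item $D$ has a Riccati first integral of degree at most $d^c$.
\item If $D$ is not the pull-back of a Riccati equation, then $D$ has an integrating factor of degree at most $d^c$, and the product of all its irreducible Darboux polynomials has degree at most $d^c$.
\end{enumerate}
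\end{Thm}

The bound depends neither on the coefficients nor on the singularities of $D$. The theorem applies in particular to elementary first integrals. The constant $c$ is effective, but we have not tried to make it small.

\begin{Thm}\label{Thm2}
Suppose that $A,B\in\ZZ[X,Y]$ have height at most $\mathcal{H}$, where $\mathcal{H}\geq2$. There is a deterministic algorithm whose only input is $D$, which uses $(d\log\mathcal{H})^{\bigO(1)}$ binary operations, and which returns one of the following:
\begin{enumerate}
\item a rational first integral;
\item a Riccati first integral;
\item the correct statement ``$D$ has no Liouvillian first integral, unless it has a rational first integral of degree larger than $d^c$''.
\end{enumerate}
If $D$ has a Liouvillian first integral and no rational one, the output is of the second kind, and the first integral returned is Liouvillian.
\end{Thm}

These theorems do not settle the whole problem. We do not bound the Darboux polynomials of a derivation without Liouvillian first integral, and we say nothing about rational first integrals of large degree.

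\subsection*{Structure of this paper}
Section \ref{S1} collects known results and elementary lemmas. In Section \ref{S2} we prove the degree bound when the integrating factor is adapted to a pencil of curves of small degree. It then remains to find the pencil. This is easy when there is no algebraic integrating factor (Section \ref{S3}). The main work is in Section \ref{S4}, where we show that an algebraic integrating factor of large degree produces such a pencil. Theorem \ref{Thm2} is proved in Section \ref{S5}, and Section \ref{S6} contains two questions.

\subsection*{Notations}
We set $\dv(A,B)=\partial_XA+\partial_YB$ and $\omega_0=B\,dX-A\,dY$. Thus $R$ is an integrating factor if and only if $R\omega_0$ is closed.

The degree of a reduced fraction $P/Q$ is $\max(\deg P,\deg Q)$. It is also the degree of its polar divisor in $\PP^2$. A rational function $x$ is \emph{non-composite} if $\CC(x)$ is algebraically closed in $\CC(X,Y)$.

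We write $\ord_C$ for the order of vanishing along an irreducible curve $C$. For a $1$-form, it is the largest power of a local equation of $C$ which divides all the coefficients. It may be fractional for algebraic functions and forms. The Schwarzian derivative of $\Phi$ with respect to $z$ is $\{\Phi,z\}$. All implied constants are absolute.

\section{Classical results}\label{S1}

Until the end of Section \ref{S4} we assume that $D$ has no rational first integral. Then $A\neq0$. There is no algebraic first integral either, because the coefficients of its minimal polynomial would be constants of $D$.

\subsection{The foliation}
We refer to \cite{Bru15} for what follows. The derivation $D$ defines a foliation $\cF$ of $\PP^2$, of degree $d_0\leq d$. It is generated by a section $v$ of $T_{\PP^2}(d_0-1)$ with isolated zeros. The divisor of a rational $1$-form defining $\cF$ has degree $-(d_0+2)$.

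The irreducible invariant algebraic curves are given by the irreducible Darboux polynomials, together with possibly the line at infinity. By Darboux's theorem there are finitely many.

Near a general point of an irreducible curve $C$ we can choose \emph{adapted coordinates} $(z,t)$: the leaves are the curves $z=\mathrm{const}$, and $v=\partial_t$ up to a unit. We take $C=\{z=0\}$ if $C$ is invariant, and $C=\{t=0\}$ otherwise. In particular:
\begin{equation}\label{logder}
\text{if $C$ is invariant, then } \ord_C v(g)\geq\ord_C g \text{ for every function } g.
\end{equation}

By Seidenberg's theorem, after finitely many blow-ups all singularities are \emph{reduced}. This means that the linear part of a local generator is not nilpotent, and that the ratio of its eigenvalues is not a positive rational number. At most two invariant curves pass through such a point, and they are smooth and transverse. Further blow-ups keep the singularities reduced, and their exceptional curves are invariant.

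\subsection{Liouvillian first integrals}
By \cite{Sin92}, $D$ has a Liouvillian first integral if and only if it has an integrating factor $R$ with $dR/R$ rational. Cousin and Pereira proved the following structure theorem, see \cite{CP14} and \cite[Theorem 2.2]{CLP22}.

\begin{Thm}[Cousin--Pereira]\label{CP}
If $D$ has a Liouvillian first integral, then either $D$ has an algebraic integrating factor, or $\cF$ is the pull-back by a rational map of a Riccati foliation which has a Liouvillian first integral.
\end{Thm}

We use it in this form.

\begin{Prop}\label{dicho}
If $D$ has a Liouvillian first integral, then one of the following holds.
\begin{enumerate}
\item $D$ has an integrating factor $h$ with $h^m\in\CC(X,Y)$ for some $m\geq1$.
\item $D$ has no algebraic integrating factor, and $\cF$ is defined by
$$\Omega=dw-\big(a(x)w+b(x)\big)dx.$$
Here $x,w\in\CC(X,Y)$ are algebraically independent, $x$ is non-composite, $a,b\in\CC(x)$, and the equation $w'=aw+b$ has no algebraic solution.
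\end{enumerate}
\end{Prop}

\begin{proof}
The quotient of two algebraic integrating factors is constant. So the conjugates of an algebraic integrating factor $h$ are constant multiples of $h$, and a power of $h$ is rational.

Suppose that there is no algebraic integrating factor. The map of Theorem \ref{CP} is dominant, since there is no rational first integral. By L\"uroth's theorem the base of the Riccati foliation has function field $\CC(x)$, and after a base change we may assume that $x$ is non-composite.

The Riccati foliation is defined by a closed multivalued form with rational logarithmic derivative. On a general fibre $\PP^1$ this form must have a zero or a singularity. These points sweep out an invariant curve, so the Riccati equation has an algebraic solution, possibly $w=\infty$. Two algebraic solutions would give an algebraic integrating factor. So there is exactly one, it is rational, and we send it to $w=\infty$.
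\end{proof}

\subsection{Riccati first integrals}
If $\Phi$ is the quotient of two solutions of $\partial_Y^2u=Fu$, then $F=-\frac12\{\Phi,Y\}$. A rational function $F$ represents a Riccati first integral if and only if it satisfies the linear equation
\begin{equation}\label{ric}
D(F)+2A\,\partial_Y(B/A)\,F=\tfrac12A\,\partial_Y^3(B/A),
\end{equation}
see \cite{CC20}.

\begin{Lem}\label{affine}
An integrating factor $R$ of degree $N$ gives a Riccati first integral of degree $\bigO(N+d)$. If such an $R$ exists, then every Riccati first integral of $D$ is Liouvillian.
\end{Lem}

\begin{proof}
Let $\Phi_0$ be a primitive of $R\omega_0$. It is represented by $F_0=\frac14\lambda^2-\frac12\partial_Y\lambda$, where $\lambda=\partial_Y(RA)/(RA)$. This proves the first claim.

For the second, choose $R$ algebraic if this is possible. If $F\neq F_0$ also satisfies \eqref{ric}, then $\sqrt{F-F_0}/A$ is an algebraic integrating factor. So $F-F_0=\epsilon^2(\partial_Y\Phi_0)^2$ with $\epsilon\in\CC^*$. The first integral represented by $F$ is then a homography of $\exp(2\epsilon\Phi_0)$.
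\end{proof}

\begin{Lem}\label{pullback}
Suppose that $D$ is the pull-back of a Riccati equation by $(x,w)$. Let $g\in\CC(x,w)$ with $g\notin\CC(x)$. Then $D$ has a Riccati first integral of degree $\bigO(d+\deg x+\deg g)$.
\end{Lem}

\begin{proof}
After a homography in $x$, the fibre $x=\infty$ contains no invariant curve. After a homography in $w$ over $\CC(x)$, the foliation is defined by
$$\Omega=dw+\big(w^2-r(x)\big)dx.$$
Let $y_1,y_2$ be independent solutions of $y''=ry$, and put $\psi_i=y_i'-wy_i$. Then
$$d\psi_i=-w\psi_i\,dx-y_i\Omega,\qquad dy_i=(\psi_i+wy_i)\,dx.$$
So $\Phi=\psi_1/\psi_2$ is a first integral. Let $\xi$ be a vector field, denote its action by a dot, and put $\mu=\Omega(\xi)$. If $\mu\neq0$, the functions $u_i=\psi_i\mu^{-1/2}$ satisfy
\begin{equation}\label{schw}
\ddot u=(\lambda^2-\dot\lambda-\mu\dot x)\,u,\qquad\text{where } \lambda=w\dot x+\dot\mu/(2\mu).
\end{equation}
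With $\xi=\partial_Y$, this shows that $F=-\frac12\{\Phi,Y\}$ is rational.

In adapted coordinates along a curve $C\subset\PP^2$ we have
$$\{\Phi,Y\}=\{\Phi,z\}(\partial_Yz)^2+\{z,Y\}.$$
The field $\partial_Y$ is holomorphic on $\PP^2$. So the last term has at most double poles, and they lie on $A=0$ and on the line at infinity. The function $\{\Phi,z\}$ depends only on $z$, so it has no pole along $C$ unless $C$ is invariant. If $k_C$ denotes the order of this pole, we get
$$\deg F\leq 2d+2+\sum_{C\text{ invariant}}k_C\deg C.$$

Suppose first that $x$ is constant on the invariant curve $C$, and put $k=\ord_Cv(x)\geq1$. Take $\xi=\partial_z$, so that $\Omega=\mu\,dz$. From $d\Omega=2w\,\Omega\wedge dx$ we get $2w\,\partial_tx=-\partial_t\mu/\mu$. Hence $\ord_Cw\geq-k$ by \eqref{logder}. From $\partial_tw=(r-w^2)\partial_tx$ we get $\ord_C(w^2-r)\geq-2k$. Therefore $\ord_C\mu\geq-2k$ and $\ord_C\lambda\geq-k$, and \eqref{schw} gives $k_C\leq2k$. The divisor of zeros of $v(x)$ has degree at most $d-1+2\deg x$, which bounds the contribution of these curves.

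Suppose now that $x$ is not constant on $C$. Near a general point of $C$, the function $\Phi$ is the composition of $(x,w)$ with a submersion to $\PP^1$. So $k_C\leq2$, and $k_C=0$ unless $(x,w)$ is ramified along $C$. In that case $(x,g)$ is also ramified along $C$. Then $C$ is a pole of $g$ or a zero of $dx\wedge dg$, and these curves have total degree $\bigO(\deg x+\deg g)$.
\end{proof}

\subsection{Complexity results}
Let $\mathcal{E}_N(D)$ be the $N$th extactic polynomial of $D$. We use the following results of \cite{Per01} and \cite{Che11}. They hold whether or not $D$ has a rational first integral.

\begin{Thm}\label{cheze}
Every Darboux polynomial of degree at most $N$ divides $\mathcal{E}_N(D)$, and $\mathcal{E}_N(D)=0$ if and only if $D$ has a rational first integral of degree at most $N$. If $A,B\in\ZZ[X,Y]$ have height at most $\mathcal{H}$, then with $(dN\log\mathcal{H})^{\bigO(1)}$ binary operations one can compute $\mathcal{E}_N(D)$, factor it if it is not zero, and compute a rational first integral if it is zero.
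\end{Thm}

\section{Integrating factors along a pencil}\label{S2}

Let $x=P/Q$ be a non-composite rational function of degree $e$, and put $\KK=\CC(x)$. An irreducible curve on a blow-up of $\PP^2$ is \emph{horizontal} if $x$ is not constant on it. Horizontal curves correspond to the places of the function field $\CC(X,Y)/\KK$.

\begin{Def}
An integrating factor $R$ is \emph{adapted to $x$} if $R=\theta/V$, where $d\theta/\theta\in\KK\,dx$, $V\in\CC(X,Y)$, and the form $\omega_0/V$ vanishes along no horizontal curve.
\end{Def}

\begin{Prop}\label{pencil}
Suppose that $D$ has an integrating factor $R$ adapted to $x$. Then either $R$ has degree at most $(d+e)^{\bigO(1)}$, or $D$ is the pull-back of a Riccati equation and has a Riccati first integral of degree at most $(d+e)^{\bigO(1)}$.
\end{Prop}

The space $\cM$ in the proof is a variant of the classical Vessiot--Guldberg algebra of a first order equation.

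\begin{proof}
\emph{Step 1: $V$ lies in a space of small dimension over $\KK$.}
We work in generic linear coordinates. The polynomial $f(T)=P(X,T)-xQ(X,T)$ then has degree $e$ in $T$, with leading coefficient in $\KK$, and it is the minimal polynomial of $Y$ over $\KK(X)$.

At a place where $X$ is finite, $Y$ is finite and $\omega_0$ is regular. So $V$ is regular there. At a place where $X$ is infinite, $Y/X$ is finite and $X^{-d-2}\omega_0$ is regular. So $X^{-d-2}V$ is regular there.

Write $f(T)/(T-Y)=\sum b_iT^i$, where $b_i\in\KK[X,Y]$ has degree at most $e-1-i$. Euler's formula gives
$$Vf'(Y)=\sum_{i<e}\Tr(Vb_i)\,Y^i,$$
where the trace is taken down to $\KK(X)$. By the above, $\Tr(Vb_i)$ is a polynomial in $X$ of degree at most $d+e+1-i$. So $V$ belongs to the $\KK$-vector space $\cV$ with basis
$$X^jY^i/f'(Y),\qquad i<e,\quad i+j\leq d+e+1.$$

\emph{Step 2: the largest stable subspace.}
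Put
$$\partial=\frac{D}{D(x)},\qquad \nabla\sigma=\frac{D(\sigma)-\dv(A,B)\,\sigma}{D(x)}.$$
We have $\nabla(1/R)=0$, hence $\nabla V=(\theta'/\theta)V\in\KK V$. Let $\cM$ be the largest $\KK$-subspace of $\cV$ which is stable under $\nabla$. It contains $V$. We claim that $\cM$ has a basis of rational functions of degree at most $(d+e)^{\bigO(1)}$.

Let $u$ be the column formed by the basis of $\cV$. Complete it to a basis $(u,\tilde u)$ of $\cV+\nabla\cV$ with some of the entries of $\nabla u$, and write $\nabla u=\Lambda u+\Theta\tilde u$. All these functions are fractions in $x,X,Y$ of degree $\bigO(d+e)$, with a common denominator of degree $\bigO(d+e)$. We clear it, reduce modulo $f$, and apply Cramer's rule. This shows that the entries of $\Lambda$ and $\Theta$ are fractions in $x$, with a common denominator, of degree at most $(d+e)^{\bigO(1)}$.

Put $\Theta_0=\Theta$ and $\Theta_{j+1}=\Lambda\Theta_j-\Theta_j'$. Let $\cM_j$ be the set of the $\alpha u$, where the row $\alpha$ over $\KK$ satisfies $\alpha\Theta_i=0$ for all $i\leq j$. Then $\cM_0=\{\sigma\in\cV:\nabla\sigma\in\cV\}$. Differentiating $\alpha\Theta_i=0$, we find
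$$\cM_{j+1}=\{\sigma\in\cM_j:\nabla\sigma\in\cM_j\}.$$
So $\cM=\cM_j$ for $j=\dim\cV$. The degree of $\Theta_j$ grows linearly with $j$, and Cramer's rule proves the claim.

\emph{Step 3: the case $\dim\cM=1$.}
Let $\sigma$ be a generator of small degree. Moving a factor in $\KK$ from $V$ to $\theta$, we may assume that $V=\sigma$. Then
$$\frac{dR}{R}=\frac{\nabla\sigma}{\sigma}\,dx-\frac{d\sigma}{\sigma},$$
so $R$ has degree at most $(d+e)^{\bigO(1)}$.

\emph{Step 4: the case $\dim\cM\geq2$.}
The space $\mathcal{G}=\cM/V$ has finite dimension, is stable under $\partial$, and strictly contains $\KK$. So $L=\KK(\mathcal{G})$ is a function field in one variable over $\KK$, stable under $\partial$. We check that $\partial$ preserves every valuation ring of $L/\KK$.

At the places where all the elements of $\mathcal{G}$ are finite, this follows from Seidenberg's theorem \cite{Sei66}: a derivation of a noetherian domain containing $\QQ$ preserves its integral closure. At any other place, choose $g\in\mathcal{G}$ with a pole of maximal order, and a uniformizer $t$. If we had $\ord\partial t\leq0$, then $\partial g$ would have a pole of larger order. So $\ord\partial t\geq1$: the valuation ring and its maximal ideal are both stable. Such a place exists, and it gives an algebraic solution of the differential equation defined by $L$.

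Thus $L$ has no movable singularity, and we apply the theorem of Fuchs and Poincar\'e \cite{Mat80}. If the genus is at least $2$, then $L$ is generated by constants after a finite extension of $\KK$. If the genus is $1$, then after such an extension the equation is a translation on a constant elliptic curve. Subtracting the algebraic solution in the group law again gives new constants. Both cases are excluded, since there is no algebraic first integral.

So the genus is $0$, and $L=\KK(w)$ by Tsen's theorem. As $\partial$ preserves all the valuation rings, $\partial w$ is a polynomial of degree at most $2$ in $w$. Hence $D$ is the pull-back of a Riccati equation. The quotient of two elements of the basis of $\cM$ lies in $L\setminus\KK$ and has degree at most $(d+e)^{\bigO(1)}$. We conclude with Lemma \ref{pullback}.
\end{proof}

\section{$D$ has no algebraic integrating factor}\label{S3}

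We are in the second case of Proposition \ref{dicho}, and we keep its notations. The orbifold argument below is of the kind used in \cite{CLP22}.

\begin{Prop}\label{nonalg}
We have $\deg x\leq42d$, and $D$ has an integrating factor adapted to $x$.
\end{Prop}

\begin{proof}
Put $\theta=\exp(-\int a\,dx)$ and define $V$ by $\Omega=\omega_0/V$. The form $\theta\Omega$ is closed, so $\theta/V$ is an integrating factor. Let $C$ be a horizontal curve. If $w$ has a pole along $C$, then so does $\Omega$. Otherwise $\Omega$ cannot vanish along $C$, because $w|_C$ would be an algebraic solution. So $\theta/V$ is adapted to $x$.

For $s\in\PP^1$ we define a number $\delta_s$. If $a\,dx$ has a pole of order $n\geq2$ at $s$, put $\delta_s=n$. Otherwise the equation has at worst a regular singularity at $s$, and we put $\delta_s=1-1/k_s$, where $k_s\leq\infty$ is the order of the local monodromy.

Let $e=\deg x$. The section $dx(v)$ of $\bigO_{\PP^2}(d_0-1)\otimes x^*T_{\PP^1}$ has an effective divisor $\mathcal{T}$ of degree $d_0-1+2e$. Let $C$ be a component of multiplicity $n_C$ of the fibre over $s$. We claim that $C$ has multiplicity at least $n_C\delta_s$ in $\mathcal{T}$. We may assume $s=0$.

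If $C$ is invariant, then $\ord_Cv(x)\geq n_C$. In adapted coordinates write $\Omega=\mu\,dz$. The identity $d\Omega=a\,dx\wedge\Omega$ gives $a\,\partial_tx=\partial_t\mu/\mu$, which has no pole along $C$. The claim follows in this case.

If $C$ is not invariant, we can choose $t$ so that $x=t^{n_C}$. Then $\ord_Cv(x)=n_C-1$. The restrictions of $w$ to two general leaves $z=\mathrm{const}$ are distinct solutions which are meromorphic in $t$. So all solutions are meromorphic in $t$. Hence $a\,dx$ has at most a simple pole, $k_s\leq n_C$, and the claim follows again.

We deduce $e\,(\sum\delta_s-2)\leq d_0-1$. If $\sum\delta_s-2$ is positive, it is at least $1/42$ by Hurwitz's computation, and we are done. It remains to exclude $\sum\delta_s\leq2$.

Suppose first that $a\,dx$ has only simple poles. The monodromy group is a quotient of a spherical or Euclidean orbifold group. So it is a virtually abelian subgroup of the affine group of $\CC$. If its linear part is finite, then $\theta$ is algebraic. Otherwise it has a fixed point, which gives a rational solution. Both are excluded.

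Otherwise $a\,dx$ has one double pole, say at infinity, and all the other local monodromies are trivial. Then $\theta=r(x)e^{\lambda x}$ with $r$ rational and $\lambda\neq0$, and $b\theta\,dx$ has no residue on $\CC$. So it has a primitive $r_1(x)e^{\lambda x}$ with $r_1$ rational. Then $r_1/r$ is a rational solution, which is excluded.
\end{proof}

\section{$D$ has an algebraic integrating factor}\label{S4}

Let $h$ be an integrating factor with $h^m\in\CC(X,Y)$ and $m$ minimal. Put $\omega=h\omega_0$. We are going to prove the following result.

\begin{Prop}\label{alg}
The invariant curves $C\subset\PP^2$ with $\ord_C\omega>-1$ have total degree at most $42d$. Moreover one of the following holds.
\begin{enumerate}
\item The total degree of all the invariant curves is $\bigO(d^{13})$.
\item $h$ is adapted to a non-composite function of degree at most $42d$.
\end{enumerate}
\end{Prop}

Here is the idea. If $\omega$ has many poles, it vanishes to a high order along some curve $Z$ of small degree. Hodge theory gives a second closed form, which has a primitive $\Psi$ near $Z$. We show that $\Psi$ agrees to a high order with a function of a rational function $x$. This gives the pencil.

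\subsection{Finite and polar curves}
Let $\pi:S\to\PP^2$ be a sequence of blow-ups after which the singularities are reduced and the invariant algebraic curves have simple normal crossings. The degree of a curve $E\subset S$ is $\deg E=E\cdot\pi^*\bigO_{\PP^2}(1)$. It is zero when $E$ is exceptional.

Since $\omega$ is closed, it has order $0$ along every curve which is not invariant. An invariant curve $E\subset S$ is called \emph{finite} if $\ord_E\omega>-1$, and \emph{polar} otherwise. We denote by $\cZ$ the union of the finite curves. The next lemma is a form of a lemma of \cite{CLP22}.

\begin{Lem}\label{disjoint}
On $S$, and on every blow-up of $S$, a finite curve never meets a polar curve.
\end{Lem}

\begin{proof}
At a crossing we can write $\omega=z^{\mu}t^{\mu'}(\alpha\,dz/z+\beta\,dt/t)$, where $t\alpha\,dz+z\beta\,dt$ has an isolated reduced singularity. Closedness means
$$\mu'\alpha+t\,\partial_t\alpha=\mu\beta+z\,\partial_z\beta.$$
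Suppose $\mu>0$. If $\mu'=0$, we get $\beta(z,0)\equiv0$, so the singularity is not isolated. If $\mu'<0$, the ratio of the eigenvalues is the positive rational number $-\mu'/\mu$.
\end{proof}

Let $\sum o_EE$ be the pull-back to $S$ of the divisor of $\omega$ on $\PP^2$. We have $o_E\leq\ord_E\omega$, with equality if $E$ is not exceptional, and
$$o_E\equiv\ord_E\omega\equiv\ord_Eh\pmod 1.$$
Put $o_E^+=\max(o_E,0)$ and $\cN=\sum o_E^+E$. The divisor $\cN$ is supported in $\cZ$. Since $\sum o_EE$ is numerically equivalent to $-(d_0+2)\pi^*\bigO_{\PP^2}(1)$, every irreducible curve $E$ satisfies
\begin{equation}\label{almostnef}
\cN\cdot E\geq-(d+2)\deg E.
\end{equation}
Indeed this is clear if $o_E\leq0$. If $o_E>0$, it holds because $E$ is not a component of the negative part of $\sum o_EE$.

\subsection{A second closed form}
The use of logarithmic eigenforms in this subsection follows \cite{CLP22}.

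Let $\tilde S\to S$ be an equivariant resolution of the cyclic covering defined by $h$. Let $\chi$ be the character by which the Galois group acts on $h$. Let $U\subset\tilde S$ be the complement of the preimage of the polar curves, and let $\tilde\cZ$ be the preimage of $\cZ$. By Lemma \ref{disjoint}, $\tilde\cZ$ is a compact curve in $U$.

The form $\omega$ is holomorphic on $U$, and its local primitives are locally constant on $\tilde\cZ$. So its class lies in the kernel of $H^1(U,\CC)\to H^1(\tilde\cZ,\CC)$. This class is not zero, for a primitive of $\omega$ on $U$ would be an algebraic first integral.

\begin{Lem}\label{forms}
There are a non-empty set $\cA\subset(\ZZ/m)^*$ and closed logarithmic forms $\eta_a$ on $U$, for $a\in\cA$, with the following properties.
\begin{enumerate}
\item $\eta_a$ is an eigenform of character $\chi^a$, its class vanishes on $\tilde\cZ$, and $\eta_a\wedge\omega\neq0$.
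\item If $m\leq42$, then $\cA$ has one element. If $m>42$, then $\cA$ consists of one element of each pair $\{a,-a\}$ other than $\{1,-1\}$.
\item If $\tau\in\frac1m\ZZ$ is not an integer, the mean over $a\in\cA$ of the distance $\|a\tau\|$ from $a\tau$ to $\ZZ$ is at least $1/42$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $W$ be the part of the kernel of $H^1(U,\QQ)\to H^1(\tilde\cZ,\QQ)$ on which the group acts by faithful characters. By \cite{Del}, $W$ is a mixed Hodge structure of types $(1,0)$, $(0,1)$, $(1,1)$. The space $F^1W$ consists of closed logarithmic forms, and $W\otimes\CC=F^1W+\overline{F^1W}$.

The $\chi$-eigenspace of $W\otimes\CC$ contains the class of $\omega$. By Galois conjugation all the $\chi^a$-eigenspaces are non-zero. Hence, for each $a\in(\ZZ/m)^*$, the space $F^1W$ contains a non-zero form of character $\chi^a$ or $\chi^{-a}$. A closed rational form $\eta$ with $\eta\wedge\omega=0$ is a constant multiple of $\omega$, because $\eta/\omega$ is an algebraic constant of $D$. This gives (1) and (2) when $m>42$.

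When $m\leq42$, we must exclude $F^1W=\CC\omega$. In that case $W$ has dimension $1$, or has dimension $2$ and weight $1$. The periods of $\omega$ then form a discrete subgroup of $\CC$. So an exponential or an elliptic function of $\int\omega$ is an algebraic first integral, which is impossible.

Statement (3) is clear for $m\leq42$. If $m>42$, then $\varphi(m)\geq16$. Let $m'\geq2$ be the denominator of $\tau$. With M\"obius's function $\mu$, the mean of $\sin^2(\pi a\tau)$ over $(\ZZ/m)^*$ is $\frac12\big(1-\mu(m')/\varphi(m')\big)\geq\frac14$. After removing $a=\pm1$, the mean is still at least $1/7$. We conclude with $\|a\tau\|\geq\frac1\pi\sin^2(\pi a\tau)$.
\end{proof}

Near $\tilde\cZ$, the form $\eta_a$ has a unique primitive $\Psi_a$ which vanishes on $\tilde\cZ$. It is an eigenfunction, so $\Psi_a/h^a$ is a single-valued meromorphic function near $\cZ$ in $S$. On this neighbourhood the divisor of $\Psi_a$ is
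$$\sum_{E\subset\cZ}\gamma^a_EE+T_a,\qquad\text{with } \gamma^a_E>0 \text{ and } \gamma^a_E\equiv a\,o_E\pmod1.$$
Here $T_a$ is effective and has no component in $\cZ$. Its coefficients are integers, since every branch curve is invariant and no polar curve meets $\cZ$. We denote by $\gamma_E$ the mean of $\gamma_E^a$ over $\cA$. By Lemma \ref{forms}(3), $\gamma_E\geq1/42$.

Now put $\kappa_a=\eta_a(v)$. It is a non-zero multivalued section of $\bigO_{\PP^2}(d_0-1)$. It has no pole, because $\eta_a$ is logarithmic and $v$ is tangent to its poles. For every curve $C\subset\PP^2$ we have $\ord_C\kappa_a\equiv a\,o_C\pmod1$. If $C$ is finite, then $\ord_C\kappa_a\geq\gamma^a_C$ by \eqref{logder}. Therefore
\begin{equation}\label{degsum}
\sum_{E\subset\cZ}\gamma^a_E\deg E\leq d-1.
\end{equation}
Taking the mean of the divisors of the $\kappa_a$, we also obtain:
\begin{equation}\label{42}
\text{the finite curves and the branch curves in $\PP^2$ have total degree at most $42d$.}
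\end{equation}
This proves the first assertion of Proposition \ref{alg}.

\subsection{Two estimates on the dual graph}
Put $\Delta=2d^2$.

\begin{Lem}\label{flux}
Let $a\in\cA$, and let $E\neq E'$ be components of $\cZ$. Then $o_E^+\,(T_a\cdot E)\leq\Delta$. If $E$ meets $E'$, then
$$|o_E^+\gamma^a_{E'}-o_{E'}^+\gamma^a_E|\leq\Delta.$$
\end{Lem}

\begin{proof}
Write $g_E=\gamma^a_E$ and $r_E=o_E^+/g_E$. The function $\Psi_a^m$ is holomorphic near the compact curve $E$, so $(\sum g_{E'}E'+T_a)\cdot E=0$. Multiply this by $o_E^+$ and subtract $g_E\,(\cN\cdot E)$. The terms in $E^2$ cancel, and \eqref{almostnef} gives
$$\sum_{E'\neq E}(E\cdot E')\,g_Eg_{E'}(r_E-r_{E'})+o_E^+\,(T_a\cdot E)=-g_E\,(\cN\cdot E)\leq(d+2)\,g_E\deg E.$$
Fix a real number $r$, and add these inequalities over all $E$ with $r_E\geq r$. The terms for which $r_{E'}\geq r$ cancel in pairs, and all the remaining terms on the left are non-negative. By \eqref{degsum}, the sum on the right is at most $(d+2)(d-1)\leq\Delta$. So each remaining term is at most $\Delta$. Letting $r$ run through the numbers $r_E$ gives both claims.
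\end{proof}

Let $K_{S/\PP^2}$ be the relative canonical divisor, and let $\ell_E-1$ be the coefficient of $E$ in it. Thus $\ell_E=1$ if $E$ is not exceptional. Lengths like those of the next lemma are classical for valuative trees, see \cite{FJ04}.

\begin{Lem}\label{length}
Let $E_0,\dots,E_r$ be distinct components of $\cZ$ such that $E_i$ meets $E_{i+1}$. Then $\sum_i1/(\ell_{E_i}\ell_{E_{i+1}})\leq127d$.
\end{Lem}

\begin{proof}
The exceptional curves over a point of $\PP^2$ form a tree. Its root is the first of them, for which $\ell=2$. Give the edge $EE'$ the length $1/(\ell_E\ell_{E'})$. We show by induction on the blow-ups that the distance from the root to $E$ is at most $\frac12-\frac1{\ell_E}$.

Blowing up a point which lies on only one exceptional curve $E$ creates a curve with $\ell=\ell_E+1$. The new edge has length $\frac1{\ell_E}-\frac1{\ell_E+1}$.

Blowing up a point $E\cap E'$, where $E$ is nearer to the root, creates a curve with $\ell=\ell_E+\ell_{E'}$. The edge $EE'$ is cut in two, and its total length is unchanged. The distance from $E$ to the new curve is $\frac1{\ell_E\ell}\leq\frac1{\ell_E}-\frac1{\ell}$. This completes the induction.

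So each tree has diameter at most $1$. By \eqref{42}, our path contains $n\leq42d$ curves which are not exceptional. It consists of at most $2n$ edges containing such a curve, each of length at most $1$, and of at most $n+1$ paths inside trees. Its length is at most $3n+1\leq127d$.
\end{proof}

\subsection{Construction of the pencil}
We fix the parameters
$$j=400d,\qquad J=42^2d\,j\,\big(1+(42d)^2\big),\qquad M=254\,d^2\Delta J^2=\bigO(d^{12}).$$
Suppose that $o_C\leq M$ for all curves $C\subset\PP^2$. The divisor of $\omega$ has degree $-(d_0+2)$, and polar curves have $o_C\leq-1$. By \eqref{42}, the polar curves then have total degree at most $d+2+42dM$. This is case (1) of Proposition \ref{alg}.

\emph{From now on we suppose that some curve $Z\subset\PP^2$ has $o_Z>M$.} Consider the union of the components $E$ of $\cZ$ with $\ell_E\leq J\gamma_E$. It contains $Z$. Let $\cY$ be its connected component containing $Z$. We call \emph{neighbour} a component of $\cZ$ which meets $\cY$ and is not contained in $\cY$. Thus a neighbour $E'$ satisfies $\ell_{E'}>J\gamma_{E'}$.

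\begin{Lem}\label{heavy}
Every $E\subset\cY$ satisfies $o_E\geq127d\Delta J^2\gamma_E$. No divisor $T_a$ meets $\cY$.
\end{Lem}

\begin{proof}
Put $r_E=o_E^+/\gamma_E$. Take the mean over $a$ in Lemma \ref{flux}. For adjacent curves $E,E'$ of $\cY$ we get
$$|r_E-r_{E'}|\leq\frac{\Delta}{\gamma_E\gamma_{E'}}\leq\frac{\Delta J^2}{\ell_E\ell_{E'}}.$$
By Lemma \ref{length}, $r_E\geq r_Z-127d\Delta J^2$ on $\cY$. By \eqref{degsum}, $r_Z\geq M/d=254d\Delta J^2$. This proves the first claim. It implies $o_E>\Delta$, so the non-negative integer $T_a\cdot E$ is zero by Lemma \ref{flux}.
\end{proof}

We now need a single-valued function. When $m$ is large we obtain it from a short relation between characters, in the spirit of a theorem of Speyer used in \cite{CLP22}.

If $m\leq42$, put $\Pi=\Psi_a^m$, where $\cA=\{a\}$. If $m>42$, choose $a_0\in\cA$ with $\gamma_Z^{a_0}$ maximal. The number of ways to write $4a_0$ as an ordered sum of two units modulo $m$ is a product over the prime powers $q^n$ dividing $m$ exactly. The factor is $2^{n-1}$ for $q=2$, and $q^{n-1}(q-2)$ for odd $q$. This number is larger than $4$ as soon as $m>30$, so we can choose both units different from $\pm1$. Hence there are $a_1,a_2\in\cA$ and signs $\epsilon_1,\epsilon_2$ with $4a_0+\epsilon_1a_1+\epsilon_2a_2\equiv0\pmod m$. We put
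$$\Pi=\Psi_{a_0}^4\Psi_{a_1}^{\epsilon_1}\Psi_{a_2}^{\epsilon_2}.$$

In both cases $\Pi$ is a single-valued meromorphic function near $\cZ$, and a product of at most $42$ factors $\Psi_a^{\pm1}$. Put $p_E=\ord_E\Pi\in\ZZ$. We have $\gamma^a_Z\leq p_Z\leq42d$ for all $a\in\cA$. So the rational numbers $c_a=\gamma^a_Z/p_Z$ lie in $(0,1]$, and $p_Z/\gamma_Z\leq42^2d$.

\begin{Lem}\label{prop}
If $E$ is a component or a neighbour of $\cY$, then $\gamma^a_E=c_ap_E$ for all $a\in\cA$. In particular $0<p_E\leq42^2d\,\gamma_E$.
\end{Lem}

\begin{proof}
The claim holds for $Z$. Suppose that it holds for $E\subset\cY$, and let $E'\subset\cZ$ meet $E$. Put $t_a=p_E\gamma^a_{E'}-p_{E'}\gamma^a_E$. We have
$$o_Et_a=p_E\,(o_E\gamma^a_{E'}-o^+_{E'}\gamma^a_E)-\gamma^a_E\,(o_Ep_{E'}-o^+_{E'}p_E).$$
By Lemma \ref{flux}, the two brackets are bounded in absolute value by $\Delta$ and $42\Delta$. With Lemma \ref{heavy} we get
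$$|t_a|\leq\frac{43\,\Delta\,p_E}{o_E}\leq\frac{43\cdot42^2}{127J^2}<\frac1{42}.$$
On the other hand $t_a\equiv a\tau\pmod1$, where $\tau=p_Eo_{E'}-p_{E'}o_E\in\frac1m\ZZ$. By Lemma \ref{forms}(3), $\tau$ is an integer. So all the $t_a$ are integers, hence zero. This proves the claim for $E'$, and we conclude since $\cY$ is connected.
\end{proof}

Lemmas \ref{heavy} and \ref{prop} give the following facts.
\begin{itemize}
\item[(a)] $\Pi$ is holomorphic near $\cY$. Its zeros there are exactly the components and the neighbours of $\cY$.
\item[(b)] Every neighbour $E'$ satisfies $\ell_{E'}>j\big(1+(42d)^2\big)p_{E'}$.
\item[(c)] For $a\in\cA$ and a suitable integer $n\geq1$, the function $G_a=\Psi_a^n/\Pi^{nc_a}$ is single-valued, holomorphic and non-vanishing near $\cY$.
\end{itemize}
These facts remain true if we blow up $S$ further and replace $\cY$ by its preimage.

The next proposition is a quantitative variant of Neeman's criterion for the existence of a fibration \cite{Nee89}.

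\begin{Prop}\label{neeman}
There is a non-composite rational function $x$ of degree at most $42d$, vanishing on $Z$, with the following property. For every function $G$ holomorphic near $\cY$, there is a polynomial $P$ such that $G/\Pi^j-P(1/x)$ has no pole along $Z$.
\end{Prop}

\begin{proof}
Let $S\to S_1\to\PP^2$ be a factorization of $\pi$ through a smooth surface, and put $K=K_{S/S_1}$. Let $i\geq1$ be such that every neighbour $E'$ has coefficient at least $i\,p_{E'}$ in $K$. Put $\cY_p=\sum_{E\subset\cY}p_EE$. By (a), $G/\Pi^i$ defines a global section of the sheaf $\bigO_S(K+i\cY_p)/\bigO_S(K)$, which is supported on $\cY$. Since $S_1$ is rational,
$$H^1\big(S,\bigO_S(K)\big)=H^1(S_1,\bigO_{S_1})=0.$$
So this section lifts to a rational function $y$ with the following property:
\begin{itemize}
\item[($\dagger$)] on $S_1$, the poles of $y$ are images of components of $\cY$, and $y-G/\Pi^i$ has no pole along any component of $\cY$ which is not contracted in $S_1$.
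\end{itemize}

We first take $S_1=\PP^2$, $i=1$ and $G=1$, which is allowed by (b). We get a function $y_1$ whose polar divisor is the image of $\cY_p$. Its degree $k$ satisfies $1\leq k\leq42d$, by \eqref{degsum}.

Now let $S_1$ be obtained by blowing up the base points of the pencil $y_1$. We blow up $S$ so that it dominates $S_1$. Let $n_1,n_2,\dots$ be the multiplicities of the base points, including the infinitely near ones, so that $\sum n_s^2=k^2$. By the proximity inequalities, the coefficients of the total transform of the $s$th exceptional curve are at most $n_s$. So the coefficients of $K_{S_1/\PP^2}$ are at most $k^2$.

Let $\ell^1_{E'}-1$ be the coefficient of $E'$ in $K$. The exceptional locus of $S_1\to\PP^2$ has normal crossings, so its reduced equation vanishes to order at most $\ell^1_{E'}$ along $E'$. Hence $\ell_{E'}\leq(1+k^2)\ell^1_{E'}$. By (b), $\ell^1_{E'}>j\,p_{E'}$ for every neighbour. So ($\dagger$) is available on $S_1$ for all $i\leq j$.

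Take $i=1$ and $G=1$ on $S_1$. The function obtained differs from $y_1$ by a function without poles on $\PP^2$, that is, by a constant. So the fibre over $\infty$ of the morphism $y_1:S_1\to\PP^1$ is exactly the image of $\cY$. This fibre is connected. By Stein factorization and L\"uroth's theorem, $y_1$ is a polynomial in $1/x$, where $x$ is non-composite of degree at most $k$. The fibre $x=0$ in $S_1$ is the image of $\cY$.

Finally take $i=j$ and any $G$. The function $y$ has poles only on the fibre $x=0$. So it is constant on the other fibres, and it is a polynomial in $1/x$.
\end{proof}

\subsection{The integrating factor is adapted to the pencil}
Now we can finish the proof of Proposition \ref{alg}.

\begin{proof}
Fix $a\in\cA$, and put
$$\vartheta=\kappa_a/v(x)=\eta_a(D)/D(x).$$
It is a non-zero element of $h^a\,\CC(X,Y)$. We first show that $d\vartheta\wedge dx=0$.

Near a general point of $Z$, choose coordinates $(z,t)$ with $x=z^n$. By Proposition \ref{neeman}, the form $d(G/\Pi^j)\wedge dx$ has no pole along $Z$. We use this for $G=1$ and for $G=G_a$. It shows that $d\log\Pi\wedge dx$ and $d\log G_a\wedge dx$ vanish to order at least $j$ along $Z$. By (c), so does $d\log\Psi_a\wedge dx$. Therefore
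$$\log\Psi_a=\gamma^a_Z\log z+\psi(z)+z^{j-n+1}u(z,t),$$
with $\psi$ and $u$ holomorphic. Since $Z$ is invariant, we get
$$\kappa_a=v(\Psi_a)=\Psi_a\Big(\big(\gamma^a_Z/z+\psi'(z)\big)v(z)+\bigO(z^{j-n+1})\Big).$$
We have $v(x)=nz^{n-1}v(z)$ and $\ord_Zv(x)\leq d+2\deg x\leq85d$. Hence $\vartheta$ is a function of $z$ multiplied by $1+\bigO(z^{j-85d})$. So the rational $2$-form $(d\vartheta/\vartheta)\wedge dx$ vanishes to order at least $j-85d=315d$ along $Z$.

Let us bound its poles on $\PP^2$. By \eqref{42}, the support of the divisor of $\kappa_a$ has degree at most $43d$. The support of the divisor of $v(x)$ has degree at most $85d+42d$. The polar divisor of $dx$ has degree at most $84d$. So the polar divisor of our $2$-form has degree at most $254d$. A non-zero $2$-form on $\PP^2$ has fewer zeros than poles. Hence $d\vartheta\wedge dx=0$.

Since $x$ is non-composite, $\vartheta^m\in\CC(x)$. Choose $b$ with $ab\equiv1\pmod m$, and put $\theta=\vartheta^b$. Then $h=\theta/V$ with $V$ rational, and $d\theta/\theta\in\CC(x)\,dx$.

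It remains to check that $\omega$ vanishes along no horizontal curve. Suppose that it vanishes along a horizontal curve $C$, on some blow-up of $S$. Then $C$ is invariant and finite. By Lemma \ref{disjoint}, its image in $S$ is either a component of $\cZ$ or a point outside the polar curves. In both cases $\eta_a$ has a local primitive which is constant on $C$. On the other hand $\eta_a$ and $\vartheta\,dx$ agree on the leaves, and $\vartheta\,dx$ does not vanish on $C$. This is a contradiction, so $h$ is adapted to $x$.
\end{proof}

Now we can prove Theorem \ref{Thm1}.

\begin{proof}
We apply Proposition \ref{dicho}. If $D$ has no algebraic integrating factor, then it is the pull-back of a Riccati equation, so (2) is empty. Statement (1) follows from Propositions \ref{nonalg} and \ref{pencil} and Lemma \ref{affine}.

Suppose that $D$ has an algebraic integrating factor $h$. The poles of $dh/h$ in $\CC^2$ are simple and invariant. So in case (1) of Proposition \ref{alg}, $h$ has degree $d^{\bigO(1)}$. In case (2), Proposition \ref{pencil} leaves two possibilities. Either $h$ has degree $d^{\bigO(1)}$, or $D$ is the pull-back of a Riccati equation and has a Riccati first integral of degree $d^{\bigO(1)}$. In the second situation there is nothing more to prove.

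If $h$ has degree $d^{\bigO(1)}$, then (1) follows from Lemma \ref{affine}. The polar curves in $\CC^2$ are poles of $dh/h$, and the finite curves have total degree at most $42d$. This gives (2).
\end{proof}

\section{Computation of the first integral}\label{S5}

In this section $A,B\in\ZZ[X,Y]$, and we make no assumption on the first integrals of $D$. Let $c$ be an integer for which Theorem \ref{Thm1} holds.

\medskip
\noindent\textbf{\textsf{Algorithm Liouv-First-Int}}\\
\textsf{Input:} A derivation $D=A\partial_X+B\partial_Y$ of degree at most $d$.\\
\textsf{Output:} One of the three answers of Theorem \ref{Thm2}.
\begin{enumerate}
\item Set $N:=d^c$ and compute $\mathcal{E}_N(D)$.
\item If $\mathcal{E}_N(D)=0$, compute a rational first integral and return it.
\item Factor $\mathcal{E}_N(D)$ over $\QQ$. Let $P$ be the product of its distinct irreducible factors $f$ such that $f$ divides $D(f)$.
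\item Substitute $F=U/(AP)^N$ in \eqref{ric}, where $U$ is an unknown polynomial of degree at most $N+N\deg(AP)$. Solve the resulting linear system over $\QQ$.
\item If there is a solution, return $F$. Otherwise return the third answer.
\end{enumerate}

\begin{Prop}\label{correct}
The algorithm \textsf{Liouv-First-Int} is correct. If $D$ has a Liouvillian first integral and no rational one, it returns a Riccati first integral.
\end{Prop}

\begin{proof}
The first two answers are correct by Theorem \ref{cheze} and equation \eqref{ric}. Suppose that $D$ has a Liouvillian first integral and no rational one. Then $\mathcal{E}_N(D)\neq0$. By Theorem \ref{Thm1}, equation \eqref{ric} has a solution $F\in\CC(X,Y)$ of degree at most $N$.

Let $f$ be an irreducible factor of its denominator which does not divide $A$. If $f$ were not a Darboux polynomial, $D(F)$ would have a pole along $f=0$ of larger order than the other terms of \eqref{ric}. So $f$ is a Darboux polynomial of degree at most $N$. Its conjugates are Darboux polynomials too, hence $f$ divides $P$.

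Thus $F$ has the form used in Step 4. The linear system has rational coefficients and a complex solution, so it has a rational solution. This proves the second assertion, and it shows that the third answer is correct when it is given.
\end{proof}

Now we can prove Theorem \ref{Thm2}.

\begin{proof}
Since $N=d^c$, Theorem \ref{cheze} shows that Steps 1 to 3 use $(d\log\mathcal{H})^{\bigO(1)}$ binary operations. The polynomial $(AP)^N$ and the linear system of Step 4 have bit-size $(d\log\mathcal{H})^{\bigO(1)}$, and linear systems over $\QQ$ are solved in polynomial time. We conclude with Proposition \ref{correct} and Lemma \ref{affine}.
\end{proof}

\section{Open questions}\label{S6}

\subsection{The exponent}
Our exponent $c$ is far too large for practical use, although the pencils of Sections \ref{S3} and \ref{S4} have degree linear in $d$. The losses come from Cramer's rule in Proposition \ref{pencil} and from the threshold $M$. Does Theorem \ref{Thm1} hold with a bound which is linear in $d$?

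\subsection{Recognizing quadratures}
The algorithm may also return a Riccati first integral which is not Liouvillian. Distinguishing the two situations amounts to testing a second order linear equation for Liouvillian solutions. Kovacic's algorithm \cite{Kov86} does this, but on example \eqref{hermite} it computes the Hermite polynomial $H_n$, whose size is exponential. Can the test be done in polynomial time, without writing down the solutions?

\end{document}
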